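\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbf E}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Sbar}{\overline S}
\newcommand{\bhat}{\hat\beta}
\newcommand{\e}{\epsilon}
\newcommand{\w}{\omega}
\newcommand{\G}{\Gamma}
\newcommand{\delbar}{\overline\partial}
\newcommand\vol{\operatorname{vol}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\pr{\operatorname{pr}}
\renewcommand\Re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\theoremstyle{remark}
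\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Ceresa Normal Function in Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The curvature of the biextension metric of the Ceresa cycle is a semi-positive form on the moduli space of curves of genus $g$. Hain and Gao--Zhang proved that its volume is positive. We determine this volume asymptotically. Once the form is scaled to represent $\kappa_1$, the ratio of its volume to the Weil--Petersson volume tends to $1.19\ldots\times10^{-5}$. This number is the limiting probability that a random hyperbolic surface has no closed geodesic shorter than $\pi\sqrt2$. We also prove that the two forms are asymptotically equal at surfaces with large injectivity radius and a spectral gap. In particular, the Ceresa normal function has maximal rank at each such surface.
\end{abstract}

\maketitle

\section{Introduction}

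Suppose that $g\ge3$ and let $n=3g-3$ be the dimension of the moduli stack $\cM_g$ of smooth curves of genus $g$. The Ceresa cycle defines a normal function $\nu$ over $\cM_g$. The biextensions of $\nu$ by itself form a line bundle, and the periods of the underlying real biextensions define a metric on it \cite{hain:biext,hain-reed}. The Chern form $\beta$ of this metric is the {\em Hain--Reed form}. It is semi-positive. Its null space is the kernel of the derivative of $\nu$, viewed as a section of a flat bundle of real tori \cite{hain:normal}. We call $\int_{\cM_g}\beta^n$ the {\em volume} of $\nu$.

The volume is positive exactly when $\nu$ has rank $n$ at some point. Hain \cite{hain:rank} proved that it does by studying $\nu$ near the boundary divisor $\Delta_0$. The last step of his proof rests on his computation of the periods of unipotent real biextensions \cite{hain:periods}. Gao and Zhang \cite{gao-zhang} gave a different proof. They also identified the volume of $\nu$, up to normalization, with the volume of the adelic line bundle that computes the Beilinson--Bloch height of the Ceresa cycle. Its positivity is the source of their Northcott theorem. Neither proof estimates the volume.

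Set $\kappa=\kappa_1=12\lambda-\delta$, and let $\w$ be the multiple of the Weil--Petersson form that represents $\kappa$. The form $\beta$ represents $(8g+4)\lambda$ on $\cM_g$, so that
$$
\bhat:=\frac{3}{2g+1}\,\beta
$$
is cohomologous to $\w$ there.

\begin{bigtheorem}
\label{thm:volume}
The volume of the Ceresa normal function satisfies
$$
\lim_{g\to\infty}\frac{\int_{\cM_g}\bhat^{\,n}}{\int_{\cM_g}\w^n}
=\exp\Big(-\int_0^{\pi\sqrt2}\frac{\cosh s-1}{s}\,ds\Big)=1.19\ldots\times10^{-5}.
$$
Moreover, the ratio of $\int_{\cM_g}\beta^n$ to the volume of the Moriwaki divisor
$$
M=(8g+4)\lambda-g\,\delta_0-\sum_{1\le h\le g/2}4h(g-h)\,\delta_h
$$
tends to $1$.
\end{bigtheorem}

Denote the limit by $c$. By the asymptotics of Weil--Petersson volumes \cite{mz}, the theorem says that
$$
\int_{\cM_g}\beta^{3g-3}\sim c\,C_{MZ}\Big(\frac{2g+1}3\Big)^{3g-3}\,
\frac{2^{g-3}\,(3g-3)!\,(2g-3)!}{\pi^{2g}\sqrt g},
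$$
where $C_{MZ}$ is the Mirzakhani--Zograf constant. By a theorem of Mirzakhani and Petri \cite{mp}, $c$ is also the limiting probability that a Weil--Petersson random surface has systole greater than $\pi\sqrt2$.

The biextension metric extends to a singular metric on $M$. Its singularities are measured by the {\em height jump} \cite{hain:normal,bp}, and they make $\int\beta^n$ hard to compute. By \cite{djs}, the jump is non-zero at every stable curve except the tree-like curves and the unions of two smooth rational curves. It is a non-linear function of the edge lengths of the dual graph, and in codimension two it can already be of order $g^2$. The second assertion of the theorem says that it nevertheless costs a vanishing fraction of the volume.

Our second result compares the two forms at individual points.

\begin{bigtheorem}
\label{thm:metric}
For all $\eta,\e>0$ there is $R>0$ with the following property. If $X$ is a compact hyperbolic surface of any genus, with injectivity radius at least $R$ and first non-zero Laplace eigenvalue at least $\eta$, then
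$$
(1-\e)\,\w\le\bhat\le(1+\e)\,\w
$$
at the moduli point of $X$. In particular, when $\e<1$, the normal function $\nu$ has rank $3g-3$ at $X$.
\end{bigtheorem}

The principal congruence covers of a compact Shimura curve have a uniform spectral gap and growing injectivity radius \cite{buser-sarnak}. So in high level they are specific curves at which the rank is maximal. For small $\eta$, the hypotheses also hold on a subset of $\cM_g$ whose Weil--Petersson probability stays bounded away from zero as $g\to\infty$ \cite{mirz:growth,mp}. The theorem does not determine the whole locus where the rank drops.

\subsection{Overview}

Section~\ref{sec:metric} bounds the volume above by the volume of a divisor on $\Mbar_g$, and below by the growth of the sections of $m\kappa$ that are bounded in the biextension metric. In Section~\ref{sec:jump} we show that a section is bounded if it vanishes to order $m/2$ along the boundary and to a moderate order along each stratum of curves with two smooth components. This is the key step. It applies the sparsest cut theorem of Arora, Rao and Vazirani \cite{arv} to the resistance metric of the dual graph. Their loss of $\sqrt{\log g}$ is just small enough for the estimates of Section~\ref{sec:count}. Those estimates would not tolerate the loss of $\log g$ in the classical flow--cut theorem. Section~\ref{sec:linear} counts the sections that vanish to a given order along the boundary, and Section~\ref{sec:proof1} completes the proof of Theorem~\ref{thm:volume}.

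The last two sections can be read independently of these. They prove Theorem~\ref{thm:metric} by comparing the derivative of $\nu$ with its analogue on the hyperbolic plane, where it can be computed exactly.

\begin{remark}
Counting sections by their order of vanishing along the boundary goes back to Tai. Bakker and Grushevsky \cite{bg} combine it with Weil--Petersson volumes to bound the slope of $\Mbar_g$. Holomorphic Morse inequalities are used in \cite{gao-zhang} to prove the volume identity. Theorem~\ref{thm:metric} is modelled on Kazhdan's theorem that the Bergman metrics in a tower of covers converge to the hyperbolic metric; see the appendix of \cite{mcmullen}. Kawazumi \cite{kawazumi} compares the forms built from the harmonic volume with those built from the Arakelov metric.
\end{remark}

\subsection{A note to the reader}

Background on normal functions and biextension metrics is in \cite{hain:normal}, and on the boundary strata of $\Mbar_g$ in \cite{acg}. We use the collar lemma and the thick--thin decomposition \cite[Ch.~4]{buser} freely.

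\subsection{Conventions}

We write $\chi=2g-2$ and $dd^c=\frac i{2\pi}\partial\delbar$. If the harmonic Beltrami differential $\mu$ represents the tangent vector $v$, then $\w(v,Jv)=\|\mu\|^2/\pi^2$, where the $L^2$ norm uses the metric of curvature $-1$. The form $\w$ extends to a current on $\Mbar_g$ with continuous local potentials and with class $\kappa$, which is ample \cite{wolpert:positive,wolpert:curve}. In particular $\int\w^n=\kappa^n$.

The volume of a $\Q$-divisor $D$ is $\vol D=\lim n!\,h^0(mD)/m^n$, where $m$ is always sufficiently divisible. Results about projective manifolds are applied on a smooth finite Galois cover $\Sbar\to\Mbar_g$ that is \'etale over $\cM_g$ \cite{looijenga}, and we then divide by the degree. The letter $C$ denotes constants that do not depend on $g$.

\section{The biextension metric}
\label{sec:metric}

The biextension metric gives a metric $\|\ \|$ on $\kappa|_{\cM_g}$ with Chern form $\bhat$. Pluriharmonic functions on $\cM_g$ are constant, so this property determines the metric up to a scalar. By \cite{hain-reed,bp}, the biextension metric extends to a metric with plurisubharmonic local potentials on the line bundle $M$ over $\Mbar_g$; see also \cite[\S1.3]{djs}. Set
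$$
t_g=\frac{g-1}{2g+1}<\frac12 .
$$
Since $4h(g-h)\ge g$, the class $(\kappa-t_g\delta)-\frac3{2g+1}M$ is an effective combination of boundary divisors.

Let $W_m\subseteq H^0(\Mbar_g,m\kappa)$ be the space of sections whose norm is bounded on $\cM_g$.

\begin{proposition}
\label{prop:sandwich}
We have
$$
\limsup_m\frac{n!\dim W_m}{m^n}\le\int_{\cM_g}\bhat^{\,n}
\le\vol\Big(\frac{3M}{2g+1}\Big)\le\vol(\kappa-t_g\delta).
$$
\end{proposition}

\begin{proof}
The last inequality follows from the effectivity just noted. The middle one is Boucksom's bound \cite{boucksom} for the absolutely continuous part of a closed positive current.

For the first, regard $\|\ \|$ as a singular semi-positive metric on $\kappa$ over $\Mbar_g$. If $W_m\neq0$, a basis of $W_m$ defines a second such metric. It is at least as singular as the first, because the sections are bounded. By \cite[Thm.~1.16]{begz}, its non-pluripolar Monge--Amp\`ere mass is at most $\int\bhat^{\,n}$. So if the image of the rational map defined by $W_m$ has dimension $n$, its degree is at most $m^n\int\bhat^{\,n}$. Fujita approximation for the graded algebra $\bigoplus W_m$ \cite{kk} now gives the inequality.
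\end{proof}

We next recall how to recognize bounded sections. Let $\G$ be a stable graph of genus $g$. A vertex $v$ of genus $g_v$ and valence $p_v$ has {\em weight} $h_v=2g_v-2+p_v\ge1$. The weights sum to $\chi$. Give each edge $e$ a length $x_e>0$ and put $|x|=\sum x_e$. Let $r(u,v)$ be the effective resistance between $u$ and $v$, and set
$$
\theta=\sum_{u,v}h_uh_v\,r(u,v),\qquad
\tau=\frac14\int_\G\Big(\frac{\partial}{\partial z}r(z,y)\Big)^2dz .
$$
The sum is over ordered pairs of vertices. The integral does not depend on the point $y$. Let $\varepsilon(\G,x)$ and $\varphi(\G,x)$ be Zhang's invariants \cite{zhang}. Cinkir \cite{cinkir} proved that
$$
\varepsilon=\frac{4g-4}g\,\tau+\frac\theta{2g},\qquad
\varphi=\frac{5g-2}g\,\tau+\frac\theta{4g}-\frac{|x|}4 .
$$
The combination that we need is
\begin{equation}
\label{eqn:Phi}
\Phi(\G,x):=\varepsilon+\frac{2g-2}{2g+1}\,\varphi
=t_g|x|+18\,t_g\Big(\tau-\frac{|x|}{12}\Big)+\frac{3\theta}{4g+2}.
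\end{equation}

An {\em arc} is a holomorphic map from a disk to $\Mbar_g$ that sends the punctured disk to $\cM_g$. It determines the dual graph $\G$ of its central fiber and the lengths $x_e=\ord q_e$, where $q_e$ is the smoothing parameter of the node $e$. The order of $\delta$ along the arc is $|x|$.

\begin{proposition}
\label{prop:bounded}
Suppose that $s\in H^0(\Mbar_g,m\kappa)$ and $\e>0$. If $\ord s\ge m\big(\Phi(\G,x)+\e|x|\big)$ along every arc, then $s\in W_m$.
\end{proposition}

\begin{proof}
Write $\|\ \|=e^G\|\ \|_0$, where $\|\ \|_0$ is smooth on $\Mbar_g$. Yuan \cite[\S3.3]{yuan} constructs the Gross--Schoen adelic line bundle on a level cover $S$ of $\cM_g$. After multiplication by $\frac{2g-2}{2g+1}$, it is $\kappa$ minus an adelic divisor that is supported at infinity and whose order along an arc is $\Phi$. Its archimedean metric has Chern form $\bhat$ by \cite{dejong}; see also \cite{gao-zhang}. So, up to a constant, $G$ is the archimedean Green function of this adelic divisor.

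By definition \cite{yuan-zhang}, an adelic divisor is a limit of model divisors in the boundary topology. Hence there is a normal projective compactification of $S$ mapping to $\Mbar_g$, and a $\Q$-Cartier divisor $D$ on it supported at infinity, such that
$$
|\ord D-\Phi|\le\tfrac\e2|x|\ \text{ along all arcs},\qquad
|G-G_D|\le\tfrac\e2G_\delta+O(1).
$$
Here $G_D$ and $G_\delta$ are continuous Green functions of $D$ and $\delta$. The hypothesis gives $\operatorname{div}s\ge m(D+\frac\e2\delta)$. Therefore $\log\|s\|_0\le-m(G_D+\frac\e2G_\delta)+O(1)\le-mG+O(1)$.
\end{proof}

\section{The height jump and sparse cuts}
\label{sec:jump}

Write $r_e\le x_e$ for the resistance between the ends of the edge $e$.

\begin{lemma}
\label{lem:Phi}
We have $\Phi(\G,x)\le t_g|x|+9\theta/\chi$.
\end{lemma}

\begin{proof}
Take $y$ to be a vertex. Along an edge $e$ with ends $u$ and $v$, the function $r(\cdot,y)$ is quadratic with second derivative $-2(x_e-r_e)/x_e^2$. So $e$ contributes
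$$
\frac{(x_e-r_e)^2}{12x_e}+\frac{\big(r(u,y)-r(v,y)\big)^2}{4x_e}\le\frac{x_e}{12}+\frac{r_e}4
$$
to $\tau$, because $r$ is a metric. Next average the inequality $r_e\le r(u,w)+r(v,w)$ over the vertices $w$ with weights $h_w/\chi$, and sum over $e$. As $p_v\le3h_v$, this gives $\sum r_e\le3\theta/\chi$. The last two terms of (\ref{eqn:Phi}) therefore sum to at most $(\frac{27}4+\frac32)\theta/\chi$.
\end{proof}

For a set $A$ of vertices, let $h(A)$ be its total weight and let $\partial A$ be the set of edges that join it to its complement $A^c$. If $A$ and $A^c$ are both non-empty and connected, we call $\partial A$ a {\em bond} of {\em weight} $\min(h(A),h(A^c))$.

A metric $d$ has {\em negative type} if $\sqrt d$ embeds isometrically in a Hilbert space. The resistance metric has negative type, since $r(u,v)$ is the squared norm of the unit electrical flow from $u$ to $v$.

\begin{theorem}[Arora--Rao--Vazirani \cite{arv}]
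\label{thm:arv}
There is an absolute constant $C_0$ with the following property. Suppose that a graph with at least two vertices has edge capacities $c_e\ge0$ and positive integral vertex weights $h_v$ with sum $N$. If $d$ is a metric of negative type on its vertices, and $d_e$ is the distance between the ends of $e$, then some non-empty proper subset $A$ satisfies
$$
\frac{\sum_{e\in\partial A}c_e}{h(A)h(A^c)}\le
C_0\sqrt{\log N}\ \frac{\sum_ec_ed_e}{\sum_{u,v}h_uh_v\,d(u,v)} .
$$
\end{theorem}

This is their bound on the integrality gap for uniform sparsest cut, which is stated with all $h_v=1$. To allow weights, replace $v$ by $h_v$ points at distance zero that are joined by edges of very large capacity. Set $K=18C_0$.

\begin{proposition}
\label{prop:cuts}
Suppose that $c_e\ge0$ for each edge of $\G$, and that $\sum_{e\in F}c_e\ge Kh\sqrt{\log g}$ for every $h$ and every bond $F$ of weight $h$. Then, for all choices of edge lengths,
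$$
\Phi(\G,x)\le\sum_e(t_g+c_e)\,x_e .
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:Phi} it suffices to show that $\sum c_ex_e\ge9\theta/\chi$. If there is only one vertex, then $\theta=0$. Otherwise we claim that every set $A$ of vertices satisfies
\begin{equation}
\label{eqn:cut}
\sum_{e\in\partial A}c_e\ge\frac{K\sqrt{\log g}}\chi\,h(A)h(A^c).
\end{equation}
For bonds this follows from the hypothesis. In general $\partial A$ is a disjoint union of bonds. A path from $u\in A$ to $v\in A^c$ crosses one of them an odd number of times, and that bond separates $u$ from $v$. So summing over these bonds gives (\ref{eqn:cut}).

Now apply Theorem~\ref{thm:arv} with $d=r$ and $N=\chi$. Since $\sqrt{\log\chi}\le2\sqrt{\log g}$, we get $\sum c_ex_e\ge\sum c_er_e\ge K\theta/(2C_0\chi)=9\theta/\chi$.
\end{proof}

\section{Counting multicurves}
\label{sec:count}

Mirzakhani's volume polynomials \cite{mirz:intersection} are
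$$
V_{g,p}(\ell_1,\dots,\ell_p)=\int_{\Mbar_{g,p}}\exp\Big(2\pi^2\kappa+\frac12\sum\ell_i^2\psi_i\Big).
$$
We omit the arguments when they all vanish, and put $V_g=V_{g,0}$. For a stable graph $\G$ with $k$ edges, let $V_\G(\ell)$ be the product of the polynomials of its vertices, where both halves of the edge $e$ have length $\ell_e$. For $U\subseteq\R_{\ge0}^k$, set
$$
\E_\G(U)=\frac1{|\Aut\G|\,V_g}\int_UV_\G(\ell)\prod_e\ell_e\,d\ell_e .
$$
When $U$ is symmetric, this number has two meanings. First, it is the expected number of simple multigeodesics of type $\G$ with lengths in $U$ on a Weil--Petersson random surface \cite{mirz:geodesics}. Second, let $\Mbar_\G=\prod_v\Mbar_{g_v,p_v}$ and let $\Psi_e$ be the sum of the two $\psi$ classes of $e$. The substitution $a_e=\ell_e^2/4\pi^2$ gives
\begin{equation}
\label{eqn:dictionary}
\kappa^n\,\E_\G(U)=\frac{n!}{|\Aut\G|}\int_{\{a\,:\,\ell\in U\}}
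\Big(\int_{\Mbar_\G}e^{\kappa+\sum a_e\Psi_e}\Big)\,da .
\end{equation}

We use three known estimates \cite{mirz:growth,mz,mp}.
\begin{enumerate}[(a)]
\item $V_{g,p}(\ell)\le V_{g,p}\exp(\sum\ell_i/2)$.
\item $V_{g,p}\le C(4\pi^2)^h(h-1)!/\sqrt h$, where $h=2g-2+p$. When $p=0$, the reverse inequality holds with another constant.
\item For fixed $k$ and $\ell$, $V_{g-k,2k}(\ell)/V_g\to\prod_i\frac{\sinh(\ell_i/2)}{\ell_i/2}$ as $g\to\infty$.
\end{enumerate}
The uniformity of (b) in $p$ follows from the asymptotics for $p\le3$ and the inequality $V_{g-1,p+4}\le V_{g,p+2}$ of \cite{mirz:growth}.

\begin{lemma}
\label{lem:graphs}
For each $L>0$ there is a constant $C$ such that, for all $g$ and all $k\ge1$, the sum of $\E_\G([0,L]^k)$ over the stable graphs with $k$ edges is at most $C^kk^{-k/3}$. The graphs with more than one vertex contribute at most $C^kk^{-k/3}/g$.
\end{lemma}

\begin{proof}
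Consider the graphs with $q\le k+1$ vertices. Label the vertices, and order and orient the edges. Put $d_v=h_v-1$, so that $\sum d_v=\chi-q$. By (a), (b) and the inequality $\prod h_v\ge\chi/q$, these graphs contribute at most
$$
\frac{C^k(2k)!}{k!\,q!\,(\chi-1)!}\sum_{(p_v)}\sum_{(d_v)}\prod_v\frac{d_v!}{p_v!}.
$$
There are at most $4^k$ choices of valences. Fix one. Put $j_v=\max(p_v-3,0)\le d_v$ and $j=\sum j_v\ge\max(2k-3q,0)$. Then
$$
\prod_v\frac{d_v!}{p_v!}\le\prod_v\binom{d_v}{j_v}(d_v-j_v)!
\le\binom{\chi-q}{j}\prod_v(d_v-j_v)!\,.
$$
Repeated use of $\sum_{a+b=N}a!\,b!\le3\,N!$ bounds the sum over $(d_v)$ by $3^q(\chi-q)!/j!$. We also have
$$
\frac{(2k)!}{j!}\le(2k)^{\min(3q,2k)}\le(2k)^{2q+2k/3},\qquad
\frac1{k!\,q!}\le\frac{e^{2k}}{k^{k+q}},
$$
and $(\chi-q)!/(\chi-1)!\le(C/\chi)^{q-1}$. So the contribution is at most $C^kk^{-k/3}(k/\chi)^{q-1}$. Since $k/\chi\le3/2$, both assertions follow by summing over $q$.
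\end{proof}

For $t\ge0$, set
$$
P(t)=\exp\Big(-\int_0^{2\pi\sqrt t}\frac{\cosh s-1}s\,ds\Big).
$$
The constant in Theorem~\ref{thm:volume} is $P(1/2)$.

\begin{corollary}
\label{cor:poisson}
For each $t>0$, $(\kappa-t\delta)^n/\kappa^n\to P(t)$ as $g\to\infty$.
\end{corollary}

\begin{proof}
The branch of $\delta$ that corresponds to a node $e$ has normal class $-\Psi_e$. Therefore
$$
e^{-t\delta}=\sum_\G\frac1{|\Aut\G|}\,\xi_{\G*}\prod_e\Big(-\int_0^te^{a\Psi_e}\,da\Big),
$$
where $\xi_\G:\Mbar_\G\to\Mbar_g$ is the gluing map. By (\ref{eqn:dictionary}), the ratio in question is $\sum_\G(-1)^k\E_\G([0,L]^k)$, where $L=2\pi\sqrt t$ and $k$ is the number of edges of $\G$. The graph with one vertex and $k$ loops has $2^kk!$ automorphisms. By (a) and (c), its term tends to
$$
\frac{(-1)^k}{k!}\Big(\int_0^L\frac{2\sinh^2(s/2)}s\,ds\Big)^k .
$$
By Lemma~\ref{lem:graphs}, the other graphs contribute $O(1/g)$ and we may pass to the limit term by term.
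\end{proof}

Let $\mathcal B_g$ be the set of stable graphs of genus $g$ with two vertices and no loops. Such a graph $B$ is determined by its number $k_B$ of edges and the smaller $h_B$ of its two weights. Note that $k_B\le3h_B$.

\begin{lemma}
\label{lem:bonds}
For each $K'>0$, as $g\to\infty$,
$$
\sum_{B\in\mathcal B_g}\E_B\Big(\Big\{\sum_e\ell_e^2\le K'h_B\sqrt{\log g}\Big\}\Big)\longrightarrow0 .
$$
\end{lemma}

\begin{proof}
Write $h=h_B$ and $k=k_B$. We have $|\Aut B|\ge k!$. By (a) and (b), $V_B(\ell)/V_g\le C\binom\chi h^{-1}\exp(\sum\ell_e)$. For $0<y\le1$, the indicator function of the region is at most $\exp\big(y(K'h\sqrt{\log g}-\sum\ell_e^2)\big)$, and $\int_0^\infty\ell\,e^{\ell-y\ell^2}d\ell\le e^{2/y}$. Summing over $k$, we find that the graphs with a given $h$ contribute at most
$$
C\binom\chi h^{-1}\exp\big(yK'h\sqrt{\log g}+e^{2/y}\big).
$$
If $h\le\sqrt g$, take $y=1$. The bound is then at most $C\big(g^{-1/2}e^{K'\sqrt{\log g}}\big)^h$. If $h>\sqrt g$, take $y=(\log g)^{-3/4}$. The exponent is then $o(h)$, uniformly in $h$, while $\binom\chi h\ge2^h$. In both ranges the sum over $h$ tends to zero.
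\end{proof}

\section{Vanishing along the boundary divisor}
\label{sec:linear}

This section handles the linear term of (\ref{eqn:Phi}). The divisor $\kappa-t\delta$ is not nef when $t$ is near $1/2$, so Corollary~\ref{cor:poisson} does not yet count its sections. We represent it by a form that is positive on most of $\cM_g$.

\subsection{Length functions}

We identify real $(1,1)$-forms with hermitian forms in such a way that $dd^cf$ is the Levi form of $f$. Then $\w$ is $\|\mu\|^2/\pi$.

Suppose that $\gamma$ is a simple closed geodesic of length $\ell$ on $X$. The corresponding annular cover is $A=\{0<y<Y\}/\Z$, with coordinate $w=x+iy$ and height $Y=\pi/\ell$. Its hyperbolic metric is $|dw|^2/\sigma$, where $\sigma=\ell^{-2}\sin^2\ell y$. Let $A_W$ be the $W$-neighbourhood of its core. Consider the function
$$
u=u_\gamma=-4\pi Y=-4\pi^2/\ell
$$
on Teichm\"uller space. The plurisubharmonicity in the next lemma is due to Wolpert \cite{wolpert:length}. We need bounds that are uniform in $X$ and $g$.

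\begin{lemma}
\label{lem:length}
\begin{enumerate}
\item There is a function $c(W)$, finite for $W>0$ and tending to $1$ as $W\to\infty$, such that
$$
\frac{\ell^3}{8\pi^4}\,|\partial u(\mu)|^2\le\frac{c(W)}\pi\int_{A_W}|\mu|^2\,dA .
$$
\item The form $dd^cu$ is semi-positive. If $\ell\le L$, its trace with respect to $\w$ is at most a constant $C(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The height of an annulus is the least Dirichlet energy of a closed real $1$-form of period $1$. These forms are $\Re\big((1+b)\,dw\big)$, where $b$ lies in the real subspace $\mathcal R=\{2\phi_w:\phi\text{ real}\}$ of $L^2(A,dx\,dy)$. For the Beltrami coefficient $\zeta=z\mu$, the energy is
$$
\int\frac{|1+b-\bar\zeta(1+\bar b)|^2}{1-|\zeta|^2}
=Y-2\Re\int\zeta+\int\big(|b|^2-4\Re(\zeta b)+2|\zeta|^2\big)+\cdots .
$$
Here and in the next two paragraphs, integrals and norms use $dx\,dy$ unless $dA$ is written. Minimizing over $b$ gives
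$$
Y(z)=Y-2\Re\int\zeta+2\|\zeta\|^2-4\|\pr_{\mathcal R}\bar\zeta\|^2+O(|z|^3).
$$

Write $\bar\mu=\sigma\sum_ja_je^{2\pi ijw}$, and let $\mu_0=\sigma\bar a_0$ be the part of $\mu$ that does not depend on $x$. The linear term gives $\partial u(\mu)=4\pi\int\mu_0$. Hence $|\partial u(\mu)|^2=8\pi^3\ell^{-3}\int_A|\mu_0|^2dA$. The fraction of this integral that comes from $A_W$ depends only on $W$. Since the Fourier modes are orthogonal on $A_W$, this proves (1).

Let $\mathcal O_0$ be the space of holomorphic $L^2$ functions without constant term. Then $\mathcal R=\mathcal R_0\oplus i\R\oplus\mathcal O_0$, where $\mathcal R_0$ comes from the functions $\phi$ that vanish on the boundary. The orthogonal complement of the holomorphic functions is the real orthogonal sum $\mathcal R_0\oplus i\mathcal R_0$. Consequently
$$
\|\pr_{\mathcal R}v\|^2+\|\pr_{\mathcal R}iv\|^2=\|v\|^2+\|\pr_{\mathcal O_0}v\|^2 .
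$$
Averaging the quadratic term of $Y(z)$ over $z=1,i$ therefore gives
$$
0\le dd^cu(\mu)=8\pi\|\pr_{\mathcal O_0}\bar\mu\|^2\le8\pi\int_A|\mu-\mu_0|^2 .
$$
Put $y_0=\min(1,Y/2)$ and $A'=\{y\le y_0\}\cup\{y\ge Y-y_0\}$. We have $\sigma\le y^2$, and $\sigma\ge(2y/\pi)^2$ when $y\le Y/2$. So for $j\ge1$ a fixed fraction of $\int_0^Y\sigma^2e^{-4\pi jy}dy$ comes from $y\le y_0$. The modes with $j<0$ are symmetric to these. Thus $dd^cu(\mu)\le C\int_{A'}|\mu|^2$, and the trace is at most
$$
C\int_{A'}\sum_i|\mu_i|^2\,dx\,dy,
$$
where $\{\mu_i\}$ is a Weil--Petersson orthonormal basis.

By the mean value inequality, $\sum|\mu_i|^2\le C/\min(1,\mathrm{inj})$. We replace the right-hand side by a smooth function $\Lambda$ on $X$. On the standard collar of a geodesic of length $\ell'\le1$, let $s=\ell'\cosh d$, where $d$ is the distance to the core. There, let $\Lambda$ be a fixed smooth function of $s$ that is at least $1$, equals $1/s$ for $s\le1/2$, and equals $1$ for $s\ge1$. Put $\Lambda=1$ outside these collars. Since $1/\cosh d$ is superharmonic,
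$$
\sum|\mu_i|^2\le C\Lambda,\qquad|\nabla\log\Lambda|\le C,\qquad
\operatorname{div}\nabla\Lambda\le C .
$$

The boundary of the standard collar of $\gamma$ can enter the standard collar of another simple geodesic only if that geodesic crosses $\gamma$. Such a geodesic has length bounded below in terms of $L$. So $\Lambda\le C(L)$ on that boundary. The band $y_0/2\le y\le y_0$ lies within distance $C(L)$ of it, so $\Lambda\le C(L)$ on the band as well.

Finally, $H(y)=\int_0^1\Lambda\,dx$ satisfies $H''\le C/\sigma\le C'/y^2$ on $(0,y_0]$. So $H+C'\log y$ is concave. Extrapolating from the band gives $H(y)\le C(L)(1+|\log y|)$. This is integrable, and the other end of $A$ is treated in the same way.
\end{proof}

\subsection{Morse inequalities}

\begin{lemma}
\label{lem:morse}
Fix $g$ and a $\Q$-divisor $D$ on $\Mbar_g$. Suppose that $\Theta=\Theta_0+dd^c\phi$ on $\cM_g$, where $\Theta_0$ is a smooth Chern form of $D$ on $\Mbar_g$ and $\phi$ is smooth and bounded on $\cM_g$. Suppose also that $\pm\Theta\le a\,\w$ for some $a$. Then
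$$
|\vol D-D^n|\le\int_Z|\Theta^n|,
$$
where $Z$ is the subset of $\cM_g$ on which $\Theta$ is not positive definite.
\end{lemma}

\begin{proof}
Work on $\Sbar$. For a form that is smooth on all of $\Sbar$, the assertion follows from Demailly's inequalities \cite{demailly}
$$
\int_{\text{index}\le1}\Theta^n\le\vol D\le\int_{\text{index }0}\Theta^n
$$
and the equality $D^n=\int\Theta^n$.

In general, write $\Theta=T_1-T_2$ with $T_1=\Theta+a\w$ and $T_2=a\w$, where $a$ is so large that $D+a\kappa$ is ample. Each $T_i$ is semi-positive, and is a K\"ahler form plus $dd^c\phi_i$ with $\phi_i$ bounded. Let $s_\delta$ be the section that defines the boundary. Replace $\phi_i$ by a regularized maximum of $\phi_i+\e\log|s_\delta|^2$ and the constant $\inf\phi_i-1$. This gives smooth forms $T_{i,\e}\ge-\e\Omega$ on $\Sbar$ in the same classes, where $\Omega$ is a fixed K\"ahler form. As $\e\to0$, they converge to $T_i$ uniformly on compact subsets of the interior.

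Put $\Theta_\e=T_{1,\e}-T_{2,\e}$ and $T_\e=T_{1,\e}+T_{2,\e}+2\e\Omega$. Then $|\Theta_\e^n|\le T_\e^n$. The total mass of $T_\e^n$ tends to $(D+2a\kappa)^n$. This is also the mass of $(T_1+T_2)^n$ in the interior, because bounded potentials put no mass on a divisor \cite{bt}. So the mass of $|\Theta_\e^n|$ outside a large compact subset of the interior is small for all small $\e$. We may therefore pass to the limit in the inequality for $\Theta_\e$.
\end{proof}

\begin{proposition}
\label{prop:linear}
For each rational $t>0$, $\vol(\kappa-t\delta)/\kappa^n\to P(t)$ as $g\to\infty$.
\end{proposition}

\begin{proof}
Choose a smooth function $f$ on $[0,\infty)$ that equals $t$ near $0$, vanishes on $[3t,\infty)$, and satisfies $-\frac12\le f'\le0$. Put $L=2\pi\sqrt{3t}$. Define a function $F$ of $u=-4\pi^2/\ell$ by requiring that $F'(u)=f(\ell^2/4\pi^2)$ and that $F=0$ for $\ell\ge L$. Set
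$$
\Theta=\w+dd^c\sum_\gamma F(u_\gamma),
$$
where the sum is over all simple closed geodesics. Near the boundary, the geodesic that is pinched to the node $e$ has $u_\gamma=\log|q_e|^2+O(1)$ \cite{wolpert:curve}. Also $F(u)-tu$ is constant for small $\ell$. So $\Theta$ represents $\kappa-t\delta$ with a bounded potential. We have
\begin{equation}
\label{eqn:term}
dd^cF(u)=f\,dd^cu+f'\,\frac{\ell^3}{8\pi^4}\,|\partial u|^2 .
\end{equation}
Apply Lemma~\ref{lem:length}, taking for $W$ the width of the standard collar of a geodesic of length $L$. It shows that (\ref{eqn:term}) has trace norm at most $C_1=C_1(t)$ with respect to $\w$. If $N$ is the number of simple closed geodesics of length at most $L$, it follows that
$$
\pm\Theta\le(1+C_1N)\,\w,\qquad|\Theta^n|\le e^{C_1N}\w^n .
$$

Each of these geodesics meets at most $C_2=C_2(L)$ of the others. Indeed, if it meets one, the collar lemma bounds the injectivity radius along it from below. That bounds the number of homotopy classes of loops of length at most $2L$ based at one of its points. So some $k$ of the geodesics are disjoint, where $N\le(C_2+1)k$. In particular $N$ is bounded for fixed $g$, and Lemma~\ref{lem:morse} applies. Moreover, by Lemma~\ref{lem:graphs}, the expectation of $e^{2C_1N}$ is at most
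$$
1+\sum_{k\ge1}e^{2C_1(C_2+1)k}\,C^kk^{-k/3},
$$
which is finite and independent of $g$.

Now fix $W$ with $c(W)<2$. Suppose that the $W$-neighbourhoods of the $N$ geodesics are disjoint embedded annuli. Then (\ref{eqn:term}) and Lemma~\ref{lem:length} give $\Theta\ge(1-c(W)/2)\,\w>0$. This happens with probability tending to $1$ \cite{monk-thomas}. By the Cauchy--Schwarz inequality, $\int_Z|\Theta^n|=o(\kappa^n)$. The result follows from Lemma~\ref{lem:morse} and Corollary~\ref{cor:poisson}.
\end{proof}

\section{Proof of Theorem~\ref{thm:volume}}
\label{sec:proof1}

For $B\in\mathcal B_g$, let $Z_B$ be the quotient stack $[\Mbar_B/\Aut B]$. The map $Z_B\to\Mbar_g$ is finite and unramified. At a stable curve with dual graph $\G$, its branches are the loci $\{q_e=0:e\in F\}$, where $F$ runs over the bonds of $\G$ with $k_B$ edges and weight $h_B$. On $\Mbar_B$, its conormal bundle $N^\vee$ is a sum of nef line bundles with classes $\Psi_e$. Set
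$$
b_B=\big\lceil k_B/2+Kh_B\sqrt{\log g}\,\big\rceil .
$$

\begin{lemma}
\label{lem:suffices}
If $s\in H^0(\Mbar_g,m\kappa)$ vanishes to order at least $m/2$ along $\delta$, and to order at least $mb_B$ along every branch of every $Z_B$, then $s\in W_m$.
\end{lemma}

\begin{proof}
Consider an arc with graph $\G$ and lengths $x$. Near its center write $s=\sum s_aq^a$, where the $s_a$ are functions of the remaining coordinates. If $s_a\neq0$, the numbers $c_e=a_e/m-1/2$ satisfy the hypotheses of Proposition~\ref{prop:cuts}. Hence
$$
\ord s\ge\min_{s_a\ne0}\sum_ea_ex_e\ge m\Big(\Phi(\G,x)+\big(\tfrac12-t_g\big)|x|\Big).
$$
Since $t_g<1/2$, Proposition~\ref{prop:bounded} applies.
\end{proof}

\begin{lemma}
\label{lem:cost}
Vanishing to order $mb_B$ along the branches of $Z_B$ imposes at most
$$
\frac{m^n\kappa^n}{n!}\,\E_B\Big(\Big\{\sum_e\ell_e^2\le4\pi^2b_B\Big\}\Big)+o(m^n)
$$
linear conditions on $H^0(\Mbar_g,m\kappa)$.
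\end{lemma}

\begin{proof}
Write $b=b_B$. A section that vanishes to order $j$ has a leading term in $H^0(Z_B,m\kappa\otimes\Sym^jN^\vee)$. So the number of conditions is at most
$$
\sum_{j\le mb}h^0(Z_B,m\kappa\otimes\Sym^jN^\vee)=h^0\big(\mathbb P,m(\kappa+bH)\big),
$$
where $\mathbb P=\operatorname{Proj}\Sym(N^\vee\oplus\mathcal O)$ and $H$ is its hyperplane class.

The stack $\mathbb P$ has dimension $n$. Its generic stabilizer is trivial, because the automorphism group of a stable curve of genus at least $3$ acts faithfully on the tangent space of its deformation space. The class $\kappa+bH$ is nef. So the last dimension is $m^n\int_{\mathbb P}e^{\kappa+bH}+o(m^n)$. The push-forward of $e^{bH}$ to the base is the integral of $e^{\sum a_e\Psi_e}$ over the simplex $\{a_e\ge0,\ \sum a_e\le b\}$. Now use (\ref{eqn:dictionary}).
\end{proof}

Since $k_B\le3h_B$, there is an absolute constant $K'$ with $4\pi^2b_B\le K'h_B\sqrt{\log g}$. Impose the conditions of Lemma~\ref{lem:cost}, for all $B\in\mathcal B_g$, on the sections of $m(\kappa-\delta/2)$. Let $m\to\infty$ with $g$ fixed. Lemmas~\ref{lem:suffices}, \ref{lem:cost} and \ref{lem:bonds}, together with Proposition~\ref{prop:sandwich}, give
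$$
\vol(\kappa-\delta/2)-o(\kappa^n)\le\int_{\cM_g}\bhat^{\,n}
\le\vol\Big(\frac{3M}{2g+1}\Big)\le\vol(\kappa-t_g\delta)
$$
as $g\to\infty$. By Proposition~\ref{prop:linear}, the left-hand side is $(P(1/2)+o(1))\kappa^n$. For each rational $0<t<1/2$ and all large $g$, the right-hand side is at most $\vol(\kappa-t\delta)=(P(t)+o(1))\kappa^n$. Since $P$ is continuous, both middle terms are asymptotic to $P(1/2)\,\kappa^n$. \qed

\section{The derivative of the normal function}
\label{sec:derivative}

Let $\Sigma$ be either a compact hyperbolic surface $X$ or the hyperbolic disk $\D$. Let $\Delta\ge0$ be its Hodge Laplacian. Give the $(1,0)$-forms the inner product $\langle\alpha,\alpha'\rangle=i\int\alpha\wedge\bar\alpha'$, and let $\Pi$ be the projection onto the $L^2$ holomorphic forms. The operator $S=2\Delta^{-1}\delbar^*$ takes a $(0,1)$-form $\xi$ to the $L^2$ function $f$ for which $\xi-\delbar f$ is harmonic. When $\Sigma=X$, the function $f$ has mean zero.

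For a bounded, square integrable Beltrami differential $\mu$, set
\begin{equation}
\label{eqn:tensor}
c_\mu(\alpha_1,\alpha_2,\alpha_3)=
\big\langle S(\mu\Pi\alpha_1)\,\Pi\alpha_2-S(\mu\Pi\alpha_2)\,\Pi\alpha_1,\ \Pi\alpha_3\big\rangle .
\end{equation}
Put $\|c_\mu\|^2=\sum_{i<j}\sum_k|c_\mu(e_i,e_j,e_k)|^2$, where $\{e_i\}$ is an orthonormal basis of the $L^2$ $(1,0)$-forms.

The next statement combines Harris's variational formula \cite{harris} with the curvature formula of \cite{hain-reed}.

\begin{proposition}
\label{prop:harris}
Let $\{\alpha_i\}$ be an orthonormal basis of $H^0(X,\Omega^1)$. If $\mu$ represents the tangent vector $v$ at $X$, then
$$
\beta(v,Jv)=16(g-1)\|c_\mu\|^2-16\sum_i\Big|\sum_jc_\mu(\alpha_i,\alpha_j,\alpha_j)\Big|^2 .
$$
\end{proposition}

\begin{proof}
As $X$ moves in the direction $v$, the harmonic representative of a fixed class $a$ has derivative $df_a$. For holomorphic $\alpha$, we may take $f_\alpha=S(\mu\alpha)$. The functions $f_a$ are the components of the velocity of the Abel--Jacobi map in the fixed real torus. So the derivative of the harmonic volume is the restriction to primitive tensors of
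$$
a\wedge b\wedge c\longmapsto\int_Xf_a\,b\wedge c+f_b\,c\wedge a+f_c\,a\wedge b .
$$
This real functional vanishes on tensors of type $(3,0)$. Its value on $\alpha_1\wedge\alpha_2\wedge\bar\alpha_3$ is $-ic_\mu(\alpha_1,\alpha_2,\alpha_3)$. Wedging with the symplectic class multiplies the Hodge norm on $H^1(X)$ by $\sqrt{g-1}$. So the squared Hodge norm of the restriction is
$$
2\|c_\mu\|^2-\frac2{g-1}\sum_i\Big|\sum_jc_\mu(\alpha_i,\alpha_j,\alpha_j)\Big|^2 .
$$
The normal function $\nu$ is twice the harmonic volume \cite{harris,pulte}. By \cite{hain-reed}, $\beta(v,w)=2Q(\nabla_v\nu,\nabla_w\nu)$, where $Q$ is $g-1$ times the polarization that the primitive tensors inherit from $\Lambda^3H^1(X)$. So $\beta(v,Jv)$ is $8(g-1)$ times the last display.
\end{proof}

\begin{remark}
If $\alpha_2\wedge\bar\alpha_3=i\partial\delbar F$, then the real and imaginary parts of $F$ are, up to constants, periods of the real biextension of paths computed in \cite{hain:periods}. Integration by parts expresses $\langle S(\mu\alpha_1)\alpha_2,\alpha_3\rangle$ as a multiple of $\int\mu\alpha_1\wedge\partial F$. So these periods govern the derivative of $\nu$ in the interior of $\cM_g$ as well as along $\Delta_0$.
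\end{remark}

\begin{lemma}
\label{lem:disk}
On $\D$, the harmonic Beltrami differential $\mu_*=(1-|z|^2)^2\,d\bar z/dz$ satisfies $\|c_{\mu_*}\|^2=\|\mu_*\|^2/24\pi^2$.
\end{lemma}

\begin{proof}
Put $s=|z|^2$. We have $\|\mu_*\|^2=4\pi/3$. The forms $\alpha_j=d(z^j)$, $j\ge1$, are an orthogonal basis of the $L^2$ holomorphic forms, with $\|\alpha_j\|^2=2\pi j$. Direct differentiation shows that the functions $f_j=S(\mu_*\alpha_j)$ are
$$
f_1=\frac{(1-s)-(1-s)^3}{3z},\qquad f_j=-\frac j3\,z^{j-2}(1-s)^3\quad(j\ge2).
$$
So $f_i\alpha_j=f_j\alpha_i$ when $i,j\ge2$, while $f_1\alpha_j-f_j\alpha_1=\frac j3z^{j-2}(1-s)\,dz$. The last form is orthogonal to every $\alpha_k$ except $\alpha_{j-1}$, with which its inner product is $2\pi/3$. Therefore
$$
\|c_{\mu_*}\|^2=\sum_{j\ge2}\frac{(2\pi/3)^2}{(2\pi)^3j(j-1)}=\frac1{18\pi}
=\frac{\|\mu_*\|^2}{24\pi^2}.\qedhere
$$
\end{proof}

\section{Proof of Theorem~\ref{thm:metric}}
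\label{sec:proof2}

We may assume that $\eta\le1/4$ and $R\ge1$. On both $X$ and $\D$, the non-zero spectrum of $\Delta$ on functions and on $1$-forms then lies in $[\eta,\infty)$. In this section, constants depend only on $\eta$. We write $o_T(1)$ for quantities that tend to zero as $T\to\infty$, uniformly in $X$ and $\mu$.

\subsection{Truncation}

Fix a real, even Schwartz function $\phi$ with $\phi(0)=1$ whose Fourier transform is supported in $[-1,1]$. For $T\ge1$, set
$$
\Pi_T=\phi(T\sqrt\Delta),\qquad S_T=2\,\frac{1-\phi(T\sqrt\Delta)}\Delta\,\delbar^* .
$$
Both multipliers are even entire functions of $\sqrt\Delta$ of exponential type $T$. So both operators enlarge supports by at most $T$ \cite{cgt}. The spectral gap and the local elliptic estimate $\|\alpha\|_\infty\le C\|(1+\Delta)\alpha\|_2$ give
$$
\|S\|+\|\Pi\|_{2\to\infty}\le C,\qquad
\|S-S_T\|+\|\Pi-\Pi_T\|+\|\Pi-\Pi_T\|_{2\to\infty}=o_T(1).
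$$

Every operator $A$ on $(1,0)$-forms satisfies $\sum_i|Ae_i|^2\le\|A\|_{2\to\infty}^2$ pointwise. Summing over $k$, then $j$, then $i$, we obtain
$$
\sum_{i,j,k}\big|\langle S'(\mu A_1e_i)\,A_2e_j,A_3e_k\rangle\big|^2
\le\|A_3\|^2\,\|A_2\|^2_{2\to\infty}\,\|S'\|^2\,\|A_1\|^2_{2\to\infty}\,\|\mu\|^2
$$
for any bounded operator $S'$ from $(0,1)$-forms to functions. Define $c^T_\mu$ by (\ref{eqn:tensor}), with $\Pi_T$ and $S_T$ in place of $\Pi$ and $S$. Replacing one operator at a time, we find that on both surfaces
\begin{equation}
\label{eqn:truncate}
\|c_\mu\|\le C\|\mu\|,\qquad\|c_\mu-c_\mu^T\|=o_T(1)\,\|\mu\| .
\end{equation}

\subsection{Comparison with the disk}

\begin{lemma}
\label{lem:scalar}
There is a number $k_T$ such that $\|c^T_\mu\|^2=k_T\|\mu\|^2$ for every $L^2$ harmonic Beltrami differential $\mu$ on $\D$, and for every harmonic Beltrami differential on $X$ when $R>10T$.
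\end{lemma}

\begin{proof}
On $\D$, write $\langle c^T_\mu,c^T_{\mu'}\rangle=\langle\mathcal K\mu,\mu'\rangle$. The operator $\mathcal K$ is bounded and commutes with $\mathrm{PSU}(1,1)$. In each variable, the kernel of $c_\mu^T$ is supported within $2T$ of the support of $\mu$. So $\mathcal K$ enlarges supports by at most $4T$, and it extends to locally $L^2$ sections. Since it commutes with Lie derivatives along Killing fields, it acts continuously on smooth sections.

A harmonic Beltrami differential on $\D$ has an expansion
$$
\mu=(1-|z|^2)^2\sum_{j\ge0}a_j\bar z^j\,d\bar z/dz .
$$
Its terms have distinct weights under rotation, so only the term $j=0$ contributes to $(\mathcal K\mu)(0)$. Thus $(\mathcal K\mu)(0)=k_T\,\mu(0)$ for a constant $k_T$. By homogeneity, $\mathcal K\mu=k_T\mu$ for all harmonic $\mu$, square integrable or not.

If $\mu'$ is supported in a unit ball of $X$, then $\langle c^T_\mu,c^T_{\mu'}\rangle$ is computed inside the concentric ball of radius $10T$. When $R>10T$, this ball is isometric to a ball in $\D$. So the inner product equals $k_T\langle\mu,\mu'\rangle$ when $\mu$ is harmonic. Now write $\mu$ as a sum of such $\mu'$.
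\end{proof}

On $\D$, Lemma~\ref{lem:disk} and (\ref{eqn:truncate}) show that $k_T\to1/24\pi^2$. Suppose that $R>10T$. Using (\ref{eqn:truncate}) again, we conclude that every harmonic $\mu$ on $X$ satisfies
\begin{equation}
\label{eqn:main}
\|c_\mu\|^2=\Big(\frac1{24\pi^2}+o_T(1)\Big)\|\mu\|^2 .
\end{equation}

\subsection{The trace term}

Put $f_i=S(\mu\alpha_i)$ and $\rho=\sum_j|\alpha_j|^2$. Then $\rho\le C$ and $\sum\|f_i\|^2\le C\|\mu\|^2$. We have
$$
\sum_jc_\mu(\alpha_i,\alpha_j,\alpha_j)=\int_Xf_i\,\rho\,dA-\Big\langle\alpha_i,\sum_j\bar f_j\alpha_j\Big\rangle .
$$
The squares of the absolute values of the second terms sum to at most $\|\sum\bar f_j\alpha_j\|^2\le C\|\mu\|^2$.

The function $\rho=\sum|\Pi e_j|^2$ is uniformly within $o_T(1)$ of $\sum|\Pi_Te_j|^2$. The latter is constant, because the kernel of $\Pi_T$ is locally that of the disk. The functions $f_i$ have mean zero and $X$ has area $4\pi(g-1)$. So the squares of the absolute values of the first terms sum to $o_T(1)\,g\,\|\mu\|^2$.

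Proposition~\ref{prop:harris} and (\ref{eqn:main}) now give
$$
\bhat(v,Jv)=\frac{48(g-1)}{2g+1}\Big(\frac1{24\pi^2}+o_T(1)+O(1/g)\Big)\|\mu\|^2 .
$$
The genus tends to infinity with $R$, and $\w(v,Jv)=\|\mu\|^2/\pi^2$. The theorem follows by choosing first $T$ and then $R$ large. \qed

\begin{thebibliography}{99}

\bibitem{acg}
E.~Arbarello, M.~Cornalba, P.~Griffiths:
{\em Geometry of algebraic curves, II}, Springer, 2011.

\bibitem{arv}
S.~Arora, S.~Rao, U.~Vazirani:
{\em Expander flows, geometric embeddings and graph partitioning}, J.\ ACM 56 (2009), Art.~5.

\bibitem{bg}
B.~Bakker, S.~Grushevsky:
{\em The asymptotic slopes of $\overline M_g$ and $\overline A_g$}, {\sf [arXiv:2612.02343]}

\bibitem{bt}
E.~Bedford, B.~A.~Taylor:
{\em A new capacity for plurisubharmonic functions}, Acta Math.\ 149 (1982), 1--40.

\bibitem{boucksom}
S.~Boucksom:
{\em On the volume of a line bundle}, Internat.\ J.\ Math.\ 13 (2002), 1043--1063.

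\bibitem{begz}
S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi:
{\em Monge--Amp\`ere equations in big cohomology classes}, Acta Math.\ 205 (2010), 199--262.

\bibitem{bp}
P.~Brosnan, G.~Pearlstein:
{\em Jumps in the Archimedean height}, Duke Math.\ J.\ 168 (2019), 1737--1842.

\bibitem{buser}
P.~Buser:
{\em Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{buser-sarnak}
P.~Buser, P.~Sarnak:
{\em On the period matrix of a Riemann surface of large genus}, Invent.\ Math.\ 117 (1994), 27--56.

\bibitem{cgt}
J.~Cheeger, M.~Gromov, M.~Taylor:
{\em Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J.\ Differential Geom.\ 17 (1982), 15--53.

\bibitem{cinkir}
Z.~Cinkir:
{\em Zhang's conjecture and the effective Bogomolov conjecture over function fields}, Invent.\ Math.\ 183 (2011), 517--562.

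\bibitem{demailly}
J.-P.~Demailly:
{\em Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann.\ Inst.\ Fourier 35 (1985), 189--229.

\bibitem{gao-zhang}
Z.~Gao, S.-W.~Zhang:
{\em Heights of Ceresa and Gross--Schoen cycles}, {\sf [arXiv:2407.01304]}

\bibitem{hain:biext}
R.~Hain:
{\em Biextensions and heights associated to curves of odd genus}, Duke Math.\ J.\ 61 (1990), 859--898.

\bibitem{hain:normal}
R.~Hain:
{\em Normal functions and the geometry of moduli spaces of curves}, Handbook of moduli, Vol.~I, International Press, 2013, 527--578.

\bibitem{hain:periods}
R.~Hain:
{\em Periods of real biextensions}, arXiv preprint, August 2024.

\bibitem{hain:rank}
R.~Hain:
{\em The rank of the normal functions of the Ceresa and Gross--Schoen cycles}, {\sf [arXiv:2408.07809]}

\bibitem{hain-reed}
R.~Hain, D.~Reed:
{\em On the Arakelov geometry of moduli spaces of curves}, J.\ Differential Geom.\ 67 (2004), 195--228.

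\bibitem{harris}
B.~Harris:
{\em Harmonic volumes}, Acta Math.\ 150 (1983), 91--123.

\bibitem{dejong}
R.~de~Jong:
{\em Second variation of Zhang's $\lambda$-invariant on the moduli space of curves}, Amer.\ J.\ Math.\ 135 (2013), 275--290.

\bibitem{djs}
R.~de~Jong, F.~Shokrieh:
{\em Jumps in the height of the Ceresa cycle}, J.\ Differential Geom.\ 126 (2024), 169--214.

\bibitem{kk}
K.~Kaveh, A.~Khovanskii:
{\em Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann.\ of Math.\ 176 (2012), 925--978.

\bibitem{kawazumi}
N.~Kawazumi:
{\em Johnson's homomorphisms and the Arakelov--Green function}, {\sf [arXiv:0801.4218]}

\bibitem{looijenga}
E.~Looijenga:
{\em Smooth Deligne--Mumford compactifications by means of Prym level structures}, J.\ Algebraic Geom.\ 3 (1994), 283--293.

\bibitem{mcmullen}
C.~McMullen:
{\em Entropy on Riemann surfaces and the Jacobians of finite covers}, Comment.\ Math.\ Helv.\ 88 (2013), 953--964.

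\bibitem{mirz:geodesics}
M.~Mirzakhani:
{\em Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent.\ Math.\ 167 (2007), 179--222.

\bibitem{mirz:intersection}
M.~Mirzakhani:
{\em Weil--Petersson volumes and intersection theory on the moduli space of curves}, J.\ Amer.\ Math.\ Soc.\ 20 (2007), 1--23.

\bibitem{mirz:growth}
M.~Mirzakhani:
{\em Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J.\ Differential Geom.\ 94 (2013), 267--300.

\bibitem{mp}
M.~Mirzakhani, B.~Petri:
{\em Lengths of closed geodesics on random surfaces of large genus}, Comment.\ Math.\ Helv.\ 94 (2019), 869--889.

\bibitem{mz}
M.~Mirzakhani, P.~Zograf:
{\em Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom.\ Funct.\ Anal.\ 25 (2015), 1258--1289.

\bibitem{monk-thomas}
L.~Monk, J.~Thomas:
{\em The tangle-free hypothesis on random hyperbolic surfaces}, Int.\ Math.\ Res.\ Not.\ (2022), 18154--18185.

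\bibitem{pulte}
M.~Pulte:
{\em The fundamental group of a Riemann surface: mixed Hodge structures and algebraic cycles}, Duke Math.\ J.\ 57 (1988), 721--760.

\bibitem{wolpert:positive}
S.~Wolpert:
{\em On obtaining a positive line bundle from the Weil--Petersson class}, Amer.\ J.\ Math.\ 107 (1985), 1485--1507.

\bibitem{wolpert:curve}
S.~Wolpert:
{\em The hyperbolic metric and the geometry of the universal curve}, J.\ Differential Geom.\ 31 (1990), 417--472.

\bibitem{wolpert:length}
S.~Wolpert:
{\em Behavior of geodesic-length functions on Teichm\"uller space}, J.\ Differential Geom.\ 79 (2008), 277--334.

\bibitem{yuan}
X.~Yuan:
{\em Arithmetic bigness and a uniform Bogomolov-type result}, {\sf [arXiv:2108.05625]}

\bibitem{yuan-zhang}
X.~Yuan, S.-W.~Zhang:
{\em Adelic line bundles on quasi-projective varieties}, {\sf [arXiv:2105.13587]}

\bibitem{zhang}
S.-W.~Zhang:
{\em Gross--Schoen cycles and dualising sheaves}, Invent.\ Math.\ 179 (2010), 1--73.

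\end{thebibliography}
\end{document}
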